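\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{crl}{Corollary}
\newtheorem{cnj}{Conjecture}
\newtheorem{prp}{Proposition}
\newtheorem{lmm}{Lemma}
\newtheorem{rmk}{Remark}
\newtheorem{dfn}{Definition}

\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\ff}{\mathbf f}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\wh}{\widehat}
\newcommand{\leg}[2]{(\tfrac{#1}{#2})}
\newcommand{\pair}[1]{\langle #1\rangle}

\title{On the second derivatives of anticyclotomic $p$-adic $L$-functions of elliptic curves}
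\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ of conductor $N$, $p$ a prime of good ordinary reduction,
and $K$ an imaginary quadratic field of discriminant prime to $Np$.
Bertolini and Darmon conjectured a formula of Birch and Swinnerton-Dyer type for the leading term of the anticyclotomic $p$-adic $L$-function of $E/K$.
In analytic rank greater than one, Iwasawa theory gives such formulas only up to a $p$-adic unit.
We prove the exact formula, with the analytic order of the Tate-Shafarevich group, when $E$ and its twist by $K$ both have analytic rank one.
For odd $p$, we deduce the two-variable $p$-adic Birch and Swinnerton-Dyer conjecture in this case of rank two.
The main step is a formula of Gross-Kohnen-Zagier type for the anticyclotomic height of a Heegner point against a twisted Heegner point.
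\end{abstract}

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ of conductor $N$, $f=\sum a_nq^n$ the associated newform,
$K$ an imaginary quadratic field whose discriminant $D$ is prime to $N$, and $p\nmid ND$ a prime at which $E$ is ordinary.
We write $E^d$ for the twist of $E$ by $\Q(\sqrt d)$ and $\alpha\in\Z_p^\times$ for the unit root of $X^2-a_pX+p$. We put
\begin{align*}
\mathcal E_p:=(1-\alpha^{-1})(1-\leg Dp\alpha^{-1}),\qquad
\Omega:=8\pi^2\int_{\Gamma_0(N)\backslash\mathfrak H}|f(x+iy)|^2\,dx\,dy.
\end{align*}
Let $\Gamma$ be the Galois group of the $\Z_p^2$-extension of $K$.
For odd $p$, Perrin-Riou \cite{PR2} constructed a $p$-adic $L$-function $\mathcal L_p\in\Z_p[[\Gamma]]\otimes\Q_p$.
We normalize it so that it interpolates the values $\sqrt{|D|}L(E/K,\xi,1)/\Omega$ at characters $\xi$ of finite order.
In particular
\begin{align*}
\mathcal L_p(1)=\mathcal E_p^2\,\frac{\sqrt{|D|}L(E/K,1)}{\Omega}.
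\end{align*}
Each continuous homomorphism $\mu\colon\Gamma\to\Q_p$ defines a $p$-adic height pairing $\pair{\ ,\ }_\mu$ on $E(K)$.
Let $\Reg_\mu$ and $\Reg_\infty$ be the determinants of this pairing and of the N\'eron-Tate pairing over $K$, taken in the same basis of $E(K)\otimes\Q$.
The following conjecture is due to Bertolini-Darmon for anticyclotomic $\mu$. We state it in Disegni's form.

\begin{cnj}[{\cite[\S 4]{BD2}, \cite[\S 1.1]{Di}}] \label{pBSD}
Assume that $r:=\ord_{s=1}L(E/K,s)$ equals the rank of $E(K)$, and that the fraction below is rational. Then we have
\begin{align*}
\mathcal L_p(\exp(s\mu))=\mathcal E_p^2\,\frac{\sqrt{|D|}L^{(r)}(E/K,1)}{r!\,\Omega\,\Reg_\infty}\,\Reg_\mu\,s^r+O(s^{r+1}).
\end{align*}
\end{cnj}

Disegni \cite[Theorem B]{Di} proved Conjecture \ref{pBSD} for $r\le1$, building on the $p$-adic Gross-Zagier formula \cite{PR1}.
For $r\ge2$, the known results in the anticyclotomic direction come from Iwasawa theory.
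Under hypotheses on $p$ and $E[p]$, the main conjecture \cite{BD4,SU} and the theory of derived heights \cite{BD1} describe the leading term up to a $p$-adic unit.
Results of the same kind for Heegner distributions and for the $p$-adic $L$-functions of Bertolini-Darmon-Prasanna are given in \cite{AC,CHKLL,Sa}.
A main conjecture is an equality of ideals, so it does not determine the unit.

In this paper we assume that
\begin{align} \label{sign}
\text{the root numbers of $E$ and $E^D$ are both $-1$.}
\end{align}
If $r=2$, then $E(K)\otimes\Q$ has a basis $P^+,P^-$ on which complex conjugation acts by $+1,-1$.
For cyclotomic $\mu$ both sides of Conjecture \ref{pBSD} factor, and the conjecture reduces to the case of rank one.
For anticyclotomic $\mu=\lambda$ there is no such reduction: we have $\Reg_\lambda=-\pair{P^+,P^-}_\lambda^2$, which involves $E$ and $E^D$ together.
Our main result (Theorem \ref{main2}) is the equality
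\begin{align*}
\frac12\frac{d^2}{ds^2}\mathcal L_p(\exp(s\lambda))\Big|_{s=0}
=-\mathcal E_p^2\,\frac{\sqrt{|D|}L'(E,1)L'(E^D,1)}{\Omega\,\hat h(P^+)\hat h(P^-)}\,\pair{P^+,P^-}_\lambda^2,
\end{align*}
where $\hat h$ is the N\'eron-Tate height over $K$.
It follows that Conjecture \ref{pBSD} holds for every $\mu$ when $r=2$ and (\ref{sign}) is satisfied (Corollary \ref{twovar}).
The prime $p$ may be split or inert in $K$. We need no hypothesis on $E[p]$ or on the factorization of $N$.
Theorem \ref{main2} is stated in terms of the measure of Bertolini-Darmon, and in that form it includes $p=2$.

We describe the method. We take auxiliary discriminants $A<0<C$ and distribute the product $ACD$ between two imaginary quadratic fields in two ways.
\begin{itemize}
\item The discriminants $D$ and $AC$ give Gross points on a definite quaternion algebra.
Their pairing, weighted by $\lambda$ and by the character $\leg C\cdot$, computes the derivative of a square root of $\mathcal L_p(\exp(s\lambda))$.
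\item The discriminants $A$ and $CD$ give a Heegner point and a twisted Heegner point on $E$, which are multiples of $P^+$ and $P^-$.
Their height pairing is computed by intersection numbers on $X_0(N)$.
\item Both computations lead to sums over ideals in quadratic extensions of $F=\Q(\sqrt{ACD})$.
The two extensions are different. However, the signs in the sums are given by two characters which induce the same dihedral representation of $\Gal(\overline\Q/F)$.
A reciprocity law for supersingular reductions (Lemma \ref{recip}) then allows us to compare the sums term by term.
\end{itemize}
The outcome is Theorem \ref{main1}, an anticyclotomic analogue of the formula of Gross-Kohnen-Zagier \cite{GKZ}.

\begin{rmk}
\begin{enumerate}
\item Bertolini and Darmon conjectured a formula of Gross-Kohnen-Zagier type for the circle pairing over a real quadratic field \cite[\S 5]{BD3}.
That pairing is the Archimedean counterpart of $\pair{\ ,\ }_\lambda$.
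\item We count isogenies by the method of Howard-Yang \cite{HY}, and we treat the local heights at $p$ by the norm argument of Perrin-Riou \cite{PR1}.
Inducing one dihedral representation from two quadratic extensions is an idea of Hecke and Shintani \cite{Sh}.
For other relations between CM values and deformations of forms of weight one, see \cite{BLY,Da,Eh}.
\end{enumerate}
\end{rmk}

\begin{rmk}
In \cite{BD2} the rational factor is written in terms of the Tate-Shafarevich group and the Tamagawa numbers.
To pass to that form one needs the classical Birch and Swinnerton-Dyer formula for $E$ and $E^D$, which we neither prove nor use.
A proof in analytic rank at most one is announced in \cite{OA}.
\end{rmk}

In \S 2, we recall Gross points, Heegner points and the measure of Bertolini-Darmon, and we choose $A,C$.
In \S 3, we express a $p$-adic height as a limit of intersection numbers away from $p$.
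In \S 4, we introduce the dihedral characters and carry out the two computations above.
We compare them in \S 5, and we deduce the leading term formulas in \S 6.

\section{Gross points and Heegner points}

For the standard facts in this section, see \cite[\S\S 1, 2]{BD2} and \cite[\S 1.1]{CST}.
All number fields are subfields of $\overline\Q\subset\mathbb C$.
Complex conjugation is denoted by $c$ or by a bar, and $\wh V:=V\otimes\wh\Z$.
For a fundamental discriminant $d<0$ prime to $Np$, we put
\begin{align*}
K_d:=\Q(\sqrt d),\quad \OO_{d,k}:=\Z+p^k\OO_d,\quad G_{d,k}:=\wh K_d^\times/K_d^\times\wh\OO_{d,k}^\times,
\end{align*}
where $\OO_d$ is the ring of integers of $K_d$. We put $u_d:=\#\OO_d^\times/2$.

By (\ref{sign}) we have $\leg DN=-1$.
Hence there is a definite quaternion algebra over $\Q$ whose finite ramified primes are the primes $q$ inert in $K$ with $\ord_qN$ odd.
We fix an order $R$ in it, of reduced discriminant $N$ and containing $\OO_D$.

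\begin{dfn}
An object means one of the following.
\begin{enumerate}
\item A locally free right $R$-module of rank one. The degree of a non-zero morphism is the square root of the order of its cokernel.
\item An elliptic curve with a cyclic subgroup of order $N$. A morphism is a homomorphism which maps the first subgroup into the second.
\end{enumerate}
An object with an action of $\OO_d$ is called a Gross point in case {\rm(i)}, and a Heegner point in case {\rm(ii)}.
Over $\overline\Q$ we require that $\OO_d$ act on the Lie algebra through $\OO_d\subset\overline\Q$.
\end{dfn}

For $m$ prime to $N$, the morphisms of degree $m$ define the Hecke operator $T_m$.
Let $\mathcal X$ be the finite set of isomorphism classes in case (i).
The pairing $\pair{x,y}:=\frac12\#\mathrm{Isom}(x,y)$ on $\Q[\mathcal X]$ satisfies
\begin{align} \label{brandt}
\pair{x,T_my}=\tfrac12\#\{\gamma\in\Hom(x,y)\mid\deg\gamma=m\}.
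\end{align}
There is a non-zero $\ff\in\Z[\mathcal X]$, unique up to a scalar, with $T_m\ff=a_m\ff$ for all such $m$.
In case (ii), we fix a non-constant map $\varphi\colon X_0(N)\to E$ over $\Q$ with $\varphi(\infty)=0$.

Let $x$ be an object with an action of $\OO_d$.
Then $\wh K_d^\times$ acts on the objects equipped with a quasi-isogeny to $x$, by multiplying their adelic lattices.
For $k\ge1$, let $\mathcal N_k(x)$ be the set of morphisms $x\to x'$ of degree $p^k$, up to isomorphism of $x'$,
which do not factor through $x\to\mathfrak p^{-1}x$ for any prime $\mathfrak p\mid p$ of $K_d$.
It is a torsor under $\wh\OO_d^\times/\wh\OO_{d,k}^\times$.
We fix a chain $x=x_0\to x_1\to\cdots$ of morphisms of degree $p$ with $x_k\in\mathcal N_k(x)$.
When $t$ runs over representatives of $G_{d,0}$, the sets $\mathcal N_k(tx)$ together run $u_d$ times through the family $(t'x_k)_{t'\in G_{d,k}}$.

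\begin{prp}[{\cite[Theorems 1.1, 1.2]{CST}}] \label{cst}
Let $\xi$ be a primitive character of $G_{d,k}$ and put $u:=\#\OO_{d,k}^\times/2$.
\begin{enumerate}
\item If $\leg dq=\leg Dq$ for all primes $q\mid N$ and $x$ is a Gross point, then
\begin{align*}
L(E/K_d,\xi,1)=\frac{\Omega}{u^2p^k\sqrt{|d|}}\,\frac{|\sum_t\xi(t)\pair{\ff,tx_k}|^2}{\pair{\ff,\ff}}.
\end{align*}
\item If $\leg dq=1$ for all primes $q\mid N$ and $x$ is a Heegner point, then
\begin{align*}
L'(E/K_d,\xi,1)=\frac{\Omega}{u^2p^k\sqrt{|d|}}\,\frac{\hat h(\sum_t\xi(t)\varphi(tx_k))}{\deg\varphi}.
\end{align*}
\end{enumerate}
Here $\hat h$ is normalized relative to a quadratic field, so it does not depend on $d$.
\end{prp}

\begin{dfn}
Let $x_D$ be the Gross point $R$, with its chain $(x_{D,k})$. The elements
\begin{align*}
\sum_{t\in G_{D,k}}\left(\alpha^{-k}\pair{\ff,tx_{D,k}}-\alpha^{-k-1}\pair{\ff,tx_{D,k-1}}\right)[t]\in\Z_p[G_{D,k}]\quad(k\ge1)
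\end{align*}
are compatible, and define a measure $\theta$ on $G_{D,\infty}:=\varprojlim G_{D,k}$.
The anticyclotomic $p$-adic $L$-function is
\begin{align*}
\mathcal L_p^-(\xi):=\frac1{\pair{\ff,\ff}}\int\xi\,d\theta\int\xi^{-1}d\theta.
\end{align*}
\end{dfn}

We fix a continuous homomorphism $\lambda\colon G_{D,\infty}\to\Q_p$.
As a function on $\wh K^\times$, it vanishes on $K^\times$, on $\wh\Q^\times$, and on the local units away from $p$.
The symbol $O(p^k)$ denotes a quantity divisible by $p^{k-k_0}$ with $k_0$ independent of $k$.
Thus $\lambda$ is defined on $G_{D,k}$ up to $O(p^k)$.

\begin{lmm} \label{AC}
There exist fundamental discriminants $A<-4$, $C>1$ such that
\begin{enumerate}
\item $A$, $C$, $D$, $Np$ are pairwise coprime.
\item $\leg Aq=1$ and $\leg Cq=\leg Dq$ for all primes $q\mid N$.
\item $\leg Ap=\leg Dp$ and $\leg Cp=1$.
\item $L(E^A,1)L(E^C,1)\ne0$.
\end{enumerate}
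\end{lmm}

\begin{proof}
By (\ref{sign}) and (ii), both $E^A$ and $E^C$ have root number $+1$.
Among the quadratic twists with prescribed components at finitely many places and with root number $+1$,
infinitely many have non-zero central value \cite[Theorem B]{FH}.
We choose $C$ first and then $A$.
\end{proof}

We fix such $A,C$, and we let $\chi$ be the idele class character of $\Q$ attached to $\Q(\sqrt C)$. We put
\begin{align*}
F:=\Q(\sqrt{ACD}),\quad M_1:=K_AK_{CD},\quad M_2:=K_DK_{AC},\quad M:=M_1M_2.
\end{align*}
By (i), the biquadratic extension $M/F$ is unramified at all finite places.
Let $\fd=(\sqrt{ACD})$ be the different of $F$.
By (ii), the primes dividing $N$ split in $K_A$, $K_{CD}$ and $F$, and $\OO_{AC}$ embeds in every completion of $R$.
Hence there exist a Gross point $x_{AC}$ and Heegner points
\begin{align*}
x_d=(\mathbb C/\OO_d,\ \mathfrak N_d^{-1}/\OO_d),\quad \OO_d/\mathfrak N_d\cong\Z/N\Z\qquad(d=A,\ CD).
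\end{align*}
The ideal $\mathfrak N_A$ will be specified in Lemma \ref{orient}.

\begin{dfn}
We put
\begin{gather*}
Z_{A,k}:=\sum_{t\in G_{A,k}}tx_{A,k},\qquad \dot Z_{D,k}:=\sum_{t\in G_{D,k}}\lambda(t)\,tx_{D,k},\\
Z_d:=\sum_{t\in G_{d,0}}\chi(\Nm t)\,tx_d\qquad(d=CD,\ AC),
\end{gather*}
and $P_A:=\varphi(Z_{A,0})$, $P_{CD}:=\varphi(Z_{CD})\in E(M)$.
\end{dfn}

Here $\chi\circ\Nm$ is a non-trivial genus character, so $Z_{CD}$ has degree zero.

\begin{lmm} \label{stab}
We have $\int d\theta=0$. For $k\ge2$, we have
\begin{align*}
\pair{\ff,\ \alpha^{-k}\dot Z_{D,k}-p\alpha^{-k-1}\dot Z_{D,k-1}}&=\int\lambda\,d\theta+O(p^k),\\
\alpha^{-k}\varphi(Z_{A,k})-p\alpha^{-k-1}\varphi(Z_{A,k-1})&=\mathcal E_pP_A\quad\text{in }E(M)\otimes\Q_p.
\end{align*}
\end{lmm}

\begin{proof}
The first formula is a Riemann sum. Put $\varepsilon:=\leg Dp=\leg Ap$. The Hecke relations are
\begin{gather*}
T_pZ_{A,0}=Z_{A,1}+(1+\varepsilon)Z_{A,0},\qquad T_pZ_{A,1}=Z_{A,2}+(p-\varepsilon)Z_{A,0},\\
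T_pZ_{A,k}=Z_{A,k+1}+pZ_{A,k-1}\quad(k\ge2).
\end{gather*}
Since $a_p=\alpha+p\alpha^{-1}$, the left-hand side of the second formula is independent of $k$ and equals
$(\alpha^{-1}(a_p-1-\varepsilon)-\alpha^{-2}(p-\varepsilon))P_A=\mathcal E_pP_A$.
The same computation gives $\int d\theta=\mathcal E_pu_D^{-1}\sum_{t\in G_{D,0}}\pair{\ff,tx_D}$.
This is zero by Proposition \ref{cst}-(i), because $L(E/K,1)=0$.
\end{proof}

We call $m\ge1$ admissible if it is prime to $Np$ and all its prime factors split in $K_A$.

\begin{lmm} \label{proj}
There exist a positive multiple $n$ of $\deg\varphi$ and a $\Z$-linear combination $T$ of the $T_m$ with $m$ admissible,
such that $T/n$ is the projection to the $f$-eigenspace on both $S_2(\Gamma_0(N))$ and $\Q[\mathcal X]$.
\end{lmm}

\begin{proof}
The Hecke operators prime to $N$ act semisimply.
Each system of eigenvalues comes from a semisimple two-dimensional $p$-adic Galois representation $V$ unramified outside $Np$.
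Suppose that it agrees with $f$ at all admissible primes. Then $V$ and $V_f$ are isomorphic over $K_A$ by the Chebotarev density theorem.
Hence $V$ is $V_f$ or $V_f\otimes\leg A\cdot$. The latter is ramified at the primes dividing $A$, so $V\cong V_f$.
Therefore the projection is a polynomial over $\Q$ in the $T_q$ with $q$ admissible.
\end{proof}

\section{$p$-adic heights}

Let $L$ be a totally imaginary number field and $\mu\colon\wh L^\times/L^\times\to\Q_p$ a continuous homomorphism.
The canonical pairing of Mazur-Tate \cite[\S\S 1--3]{MT} on $E(L)$ is symmetric and Galois equivariant.
It is a sum $\pair{a,b}_\mu=\sum_w\pair{a,b}_{\mu,w}$ of local symbols of disjoint divisors of degree zero.
Let $i_w$ be N\'eron's symbol, normalized by $i_w(a,\mathrm{div}\,g)=\ord_wg(a)$, and let $\varpi_w$ be a uniformizer.
We use the following properties.
\begin{enumerate}
\item[(H1)] $\pair{a,\mathrm{div}\,g}_{\mu,w}=\mu_w(g(a))$. If $a$ is defined over a finite extension $L'$, then
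$\pair{\Nm_{L'/L}a,b}_{\mu,w}=\sum_{w'\mid w}\pair{a,b}_{\mu\circ\Nm,w'}$.
\item[(H2)] If $w\nmid p$, then $\pair{a,b}_{\mu,w}=\mu_w(\varpi_w)\,i_w(a,b)$.
\item[(H3)] Let $w\mid p$, and let $n_w$ be the number of points of $E$ over the residue field.
Then $n_w^2\pair{a,b}_{\mu,w}=\mu_w(z)$ for some $z\in L_w^\times$ with $\ord_wz=n_w^2\,i_w(a,b)$.
\end{enumerate}
Property (H3) restates the construction: the pair $(n_wa,n_wb)$ gives a point of the Poincar\'e biextension above the formal group,
and $z$ is its coordinate in the canonical trivialization.

We put $\lambda_M:=\lambda\circ\Nm_{M/K}$. The pairing $\frac14\pair{\ ,\ }_{\lambda_M}$ on $E(M)$ extends $\pair{\ ,\ }_\lambda$, and we denote it by the same symbol.
For a prime $\ell\ne p$, an integer $k\ge1$ and an admissible $m$, we put
\begin{align*}
I_\ell(k,m):=\frac14\sum_{w\mid\ell}\lambda_M(\varpi_w)\,(Z_{A,k}\cdot T_mZ_{CD})_w.
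\end{align*}
Here $w$ runs over places of $M$, and we intersect the closures in the standard integral model of $X_0(N)$.
The two divisors are disjoint on the generic fiber because $K_A\ne K_{CD}$.
For the same reason,
\begin{align} \label{disj}
\text{their closures are disjoint above any prime which splits in $K_A$ or $K_{CD}$.}
\end{align}
Indeed one of the two reductions is then ordinary, and its endomorphism algebra cannot contain both fields.
We extend $I_\ell(k,m)$ linearly to define $I_\ell(k,T)$.

\begin{prp} \label{height}
We have
\begin{align*}
\frac n{\deg\varphi}\pair{\varphi(Z_{A,k}),P_{CD}}_\lambda=\sum_{\ell\ne p}I_\ell(k,T)+O(p^k).
\end{align*}
\end{prp}

\begin{proof}
Let $H_k$ be the ring class field of $\OO_{A,k}$. It is unramified outside $Ap$, so $H_k\cap M=K_A$. Hence
\begin{align*}
a_k:=Z_{A,k}-(\deg Z_{A,k})\infty=\Nm_{H_kM/M}(x_{A,k}-\infty).
\end{align*}
Put $Y:=TZ_{CD}$. On $J_0(N)$ we have $T=(n/\deg\varphi)\varphi^*\varphi_*$.
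Thus $Y=\varphi^*b+\mathrm{div}\,g$, where $b$ is a divisor over $M$ of class $(n/\deg\varphi)P_{CD}$ which avoids $\varphi(\mathrm{supp}\,a_k)$.
For divisors $a$ of degree zero supported in $\mathrm{supp}\,a_k$, we define
\begin{align*}
\pair{a,Y}_{\mu,w}:=\pair{\varphi_*a,b}_{\mu,w}+\mu_w(g(a)).
\end{align*}
N\'eron's symbol is functorial, so the norm formula and (H2), (H3) hold for these symbols, with $i_w$ taken on $X_0(N)$.
The left-hand side of the proposition is $\frac14\sum_w\pair{a_k,Y}_{\lambda_M,w}$.
The closure of $Y$ does not meet the cusps, since CM curves have potentially good reduction.

The places $w\nmid Np$ contribute $\sum_{\ell\nmid Np}I_\ell(k,T)$ by (H2).

Let $w\mid\ell\mid N$. Then $\ell$ splits in $K_{CD}$.
At every point of $Y$, the $\ell$-part of the cyclic subgroup is the kernel of the same ideal.
So it is connected for all these points, or \'etale for all of them.
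Therefore they reduce to ordinary smooth points of a single component of the fiber \cite[Chap.\ III, \S 3]{GZ}.
As $\deg Y=0$, the closure of $Y$ in a regular model is orthogonal to all vertical components.
By (\ref{disj}) we obtain $i_w(a_k,Y)=0$, and also $I_\ell(k,T)=0$.

Finally let $w'\mid p$ be a place of $H_kM$.
Its residue field has bounded order because $H_k/H_0$ is totally ramified above $p$.
By Lemma \ref{AC}-(iii), the closures of $K$ and $K_A$ in $(H_kM)_{w'}$ are the same field $K_v$.
Let $z$ be given by (H3) for the pair $(x_{A,k}-\infty,Y)$, and let $z_0$ be its norm to $K_v$.
By (H1), it suffices to show that $\lambda_v(z_0)=O(p^k)$.
By class field theory, the image of $z_0$ in $G_{A,k}$ is trivial.
If $p$ is inert, this means that $z_0\in\Q_p^\times(1+p^k\OO_{K_v})$, and $\lambda_v$ vanishes on $\Q_p^\times$.
If $p$ splits, then $z$ is a unit by (\ref{disj}), so $z_0\in1+p^k\Z_p$.
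In both cases $\lambda_v(z_0)=O(p^k)$.
\end{proof}

\section{The sums $S_v$, $\dot S_v$}

In this section, we express $\pair{\dot Z_{D,k},T_mZ_{AC}}$ and $(Z_{A,k}\cdot T_mZ_{CD})_w$ in terms of one family of local sums.
We treat the two cases
\begin{align*}
(j,d,d')=(1,A,CD),\ (2,D,AC)
\end{align*}
together. We have $\OO_{M_j}=\OO_d\otimes\OO_{d'}$, and $M_j$ contains exactly $2u_d$ roots of unity.
A superscript $1$ denotes the group of elements $h$ with $h\bar h=1$.

\subsection{Modules of morphisms}

For $j=2$, let $x=x_D$ and $y=x_{AC}$.
For $j=1$, let $x,y$ be the reductions of $x_A,x_{CD}$ at a place of $\overline\Q$ not dividing $Np$ where both are supersingular.
The rule $(aa')\gamma:=a'\circ\gamma\circ\bar a$ for $a\in\OO_d$, $a'\in\OO_{d'}$ makes $\HH:=\Hom(x,y)$ an invertible $\OO_{M_j}$-module.
The adjoint of $h\in M_j$ for the degree form is $\bar h$.
Hence, as in \cite[\S 2.1]{HY}, there is a unique $F$-quadratic form $Q$ on $\HH\otimes\Q$ satisfying
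\begin{align*}
\Tr_{F/\Q}Q(\gamma)=\deg\gamma,\qquad Q(h\gamma)=h\bar h\,Q(\gamma).
\end{align*}
It is totally positive. The same construction applies to the module of maps on homology
\begin{align*}
\HH_B:=\{\gamma\in\Hom_\Z(\OO_A,\OO_{CD})\mid\gamma(\mathfrak N_A^{-1})\subset\mathfrak N_{CD}^{-1}\},
\end{align*}
with the determinant as the degree, except that $Q$ is then not totally positive.

\begin{lmm} \label{orient}
The values of $Q$ on $\Hom(x_D,x_{AC})$ generate $\mathfrak n\fd^{-1}$, where $\mathfrak n\subset\OO_F$ has norm $N$.
For a suitable choice of $\mathfrak N_A$, the values of $Q$ on $\HH_B$ generate the same ideal.
\end{lmm}

\begin{proof}
Let $\HH$ be either module, and write the ideal of values as $\mathfrak n\fd^{-1}$.
Since $M_j/F$ is unramified, the dual lattice of $\HH$ for the degree form is $\mathfrak n^{-1}\HH$.
Locally, $\HH$ is an order of reduced discriminant $N$ with a unit multiple of its norm form.
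Therefore $\mathfrak n$ is integral of norm $N$, and is not divisible by any rational prime.
Such an ideal is determined by choosing one prime of $F$ above each $q\mid N$.
Composition with the conjugation of $\OO_A\otimes\Z_q$ is semilinear for the automorphism of $M_1/K_{CD}$, which is non-trivial on $F$.
Hence conjugating the $q$-part of $\mathfrak N_A$ conjugates the $q$-part of the ideal attached to $\HH_B$. So every choice occurs.
\end{proof}

We fix this $\mathfrak N_A$ and an idele $\beta\in\wh F^\times$ generating $\mathfrak n\fd^{-1}$.
Local units of $F$ are norms of local units of $M_j$.
So the adelic completions of $\HH_B$ and $\Hom(x_D,x_{AC})$ have generators $\gamma_1$ and $\gamma_2$ with $Q(\gamma_1)=Q(\gamma_2)=\beta$.
We choose $\tau_j\in\wh M_j^\times$ such that $\tau_j\gamma_j$ is a rational element.

\begin{lmm} \label{parity}
For each totally positive $\nu\in F$, there is a prime $v$ of $F$, inert in $M_1$, such that $\ord_v(\nu/\beta)$ is odd.
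\end{lmm}

\begin{proof}
The ideal character of $M_1/F$ takes the value $\mathrm{sgn}(\Nm a)$ on a principal ideal $(a)$.
So it is $1$ on $(\nu)$ and $-1$ on $\fd$. It is $1$ on $\mathfrak n$ because the primes dividing $N$ split in $K_A$.
\end{proof}

For $e\in\wh M_j^\times$, let $t_e$ and $t_e'$ be its norms to $\wh K_d^\times$ and $\wh K_{d'}^\times$.
We have $t_e'/\bar t_e=e/\bar e$ and $\Nm t_e=\Nm t_e'$. Hence
\begin{align} \label{twist}
t_e'\circ\gamma\circ t_e^{-1}=(e/\bar e)\gamma,\qquad\Hom(t_ex,t_e'y)=(e/\bar e)\HH,
\end{align}
and the second equality preserves $Q$.

\begin{lmm} \label{class}
The maps $e\mapsto(t_e,t_e')$ and $e\mapsto e/\bar e$ induce an isomorphism
$G_{d,0}\times G_{d',0}\cong\wh M_j^1/M_j^1\wh\OO_{M_j}^1$.
\end{lmm}

\begin{proof}
The first map is surjective because the Hilbert class fields of $K_d$ and $K_{d'}$ are linearly disjoint over $\Q$.
By Hilbert 90, applied also to local units, the second map is surjective with kernel $M_j^\times\wh\OO_{M_j}^\times\wh F^\times$.
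The first map kills this group.
Conversely, let $t_e=au$ and $t_e'=a'u'$ with $a,a'$ global and $u,u'$ units.
Then $\Nm a=\Nm a'$ and $\Nm u=\Nm u'$, so $e/\bar e=(a'/\bar a)(u'/\bar u)\in M_j^1\wh\OO_{M_j}^1$.
\end{proof}

We say that an element of an $\OO_{M_j}$-module $V$ is primitive if it does not lie in $\mathfrak pV$ for any prime $\mathfrak p\mid p$ of $K_d$.
Let $m$ be prime to $Np$. Composition gives a bijection
\begin{align} \label{prim}
\coprod_{x'\in\mathcal N_k(x)}\{x'\to y\text{ of degree }m\}\ \cong\ \{\text{primitive }\gamma\in\HH\text{ of degree }mp^k\}.
\end{align}
For $b\in\wh F^\times$, we put
\begin{align*}
\mathcal I_j(b):=\{\text{primitive }h\in\wh\OO_{M_j}\mid h\bar h=b\}/\wh\OO_{M_j}^1.
\end{align*}

\begin{lmm} \label{count}
Let $\gamma_0$ generate $\wh\HH$, and let $\nu\in F$ be totally positive.
Consider the pairs $(e,\gamma)$, where $e$ runs over representatives for the group in Lemma \ref{class},
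and $\gamma\in\Hom(t_ex,t_e'y)$ is primitive with $Q(\gamma)=\nu$. Write $\gamma=(e/\bar e)h\gamma_0$.
Then $(e,\gamma)\mapsto h$ is a $2u_d$-to-one map onto $\mathcal I_j(\nu/Q(\gamma_0))$.
\end{lmm}

\begin{proof}
The map is well-defined by (\ref{twist}). Let $h$ lie in the target.
By the Hasse norm theorem, there is a rational element $\tau\gamma_0$ with $Q(\tau\gamma_0)=\nu$.
All such elements are $a\tau\gamma_0$ with $a\in M_j^1$.
We have $\tau/h\in\wh M_j^1$, and we must solve $e/\bar e\in(a\tau/h)\wh\OO_{M_j}^1$.
This determines $e$, and it determines $a$ up to $M_j^1\cap\wh\OO_{M_j}^1$, which is the group of roots of unity.
\end{proof}

\subsection{Dihedral characters}

The Hilbert symbol $(C,D)$ is trivial at the finite places of $F$ because $M/F$ is unramified there, and at the real places because $C>0$.
Hence $M$ is contained in a dihedral extension $\widetilde M/F$ of degree $8$ which is cyclic over $F(\sqrt{CD})=M_1$.
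Since $c$ is non-trivial on both $M_1$ and $M_2$, we can write
\begin{align*}
\Gal(\widetilde M/M_1)=\pair\rho,\qquad\Gal(\widetilde M/M_2)=\{1,\rho^2,\rho c,\rho^3c\}.
\end{align*}
On the decomposition group of a finite place, the map to $\Gal(\widetilde M/F)$ is the product of an unramified homomorphism and a quadratic character with values in the center.
Twisting by a global quadratic character, we see that
\begin{align} \label{unram}
\widetilde M/F\text{ can be chosen unramified at any given finite set of primes.}
\end{align}

\begin{dfn}
We define characters $\psi_j$ of $\Gal(\widetilde M/M_j)$ by
\begin{align*}
\psi_1(\rho):=i,\qquad\psi_2(\rho^2):=-1,\quad\psi_2(\rho c):=1.
\end{align*}
We regard $\psi_j$ as a character of $\wh M_j^\times/M_j^\times$, uniformizers corresponding to geometric Frobenius elements.
\end{dfn}

Both characters induce the irreducible two-dimensional representation of $\Gal(\widetilde M/F)$.
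Its determinant is the character of $M_1/F$, so $\psi_1$ is trivial on $\wh F^\times$.
The quotient of $\psi_j$ by its conjugate under $c$ cuts out $M=M_j(\sqrt C)$. Thus we have
\begin{align}
\psi_j(e/\bar e)&=\chi(\Nm t_e')\quad(e\in\wh M_j^\times), \label{genus}\\
\psi_1(gc)&=i\,\psi_2(g)\quad(g=\rho c,\ \rho^3c). \label{dihedral}
\end{align}
In the situation of Lemma \ref{count}, let $\tau\gamma_0$ be any non-zero rational element. Then (\ref{genus}) gives
\begin{align} \label{weight}
\chi(\Nm t_e')=\psi_j(h)/\psi_j(\tau).
\end{align}

From now on, the index $v$ runs over the primes of $F$ not dividing $p$ and one further symbol $v=p$, which stands for $F\otimes\Q_p$.
Then $\mathcal I_j(b)$ is the product of the finite local sets $\mathcal I_{j,v}(b)$, almost all of which consist of one element.
We put $\Lambda:=\frac12\lambda\circ\Nm_{M_2/K}$. It satisfies $\Lambda(\bar e)=-\Lambda(e)$ and $\Lambda(e/\bar e)=\lambda(t_e)$.

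\begin{dfn}
For totally positive $\nu\in F$ and a prime $\fq\nmid p$ of $F$, we put
\begin{gather*}
S_v(\nu):=\sum_{h\in\mathcal I_{2,v}(\nu/\beta)}\psi_2(h),\qquad S^\fq(\nu):=\prod_{v\ne\fq}S_v(\nu),\\
\dot S_\fq(\nu):=\sum_{h\in\mathcal I_{2,\fq}(\nu/\beta)}\psi_2(h)\Lambda(h).
\end{gather*}
\end{dfn}

\begin{lmm} \label{local}
\begin{enumerate}
\item For every $v$, we have $S_v(\nu)=\sum_{h\in\mathcal I_{1,v}(\nu/\beta)}\psi_1(h)$.
\item If $\mathcal I_{2,p}(\nu/\beta)\ne\emptyset$, then $\prod_{v\ne p}S_v(\nu)=0$.
\item $S^\fq(\nu)=0$ unless $\fq$ is inert in $M_1$ and $\ord_\fq(\nu/\beta)$ is odd.
\item Assume that $\fq$ is unramified in $\widetilde M$, inert in $M_1$, and splits as $\fQ\bar\fQ$ in $M_2$.
Then $\psi_2(\fQ)\Lambda(\fQ)=\psi_2(\bar\fQ)\Lambda(\bar\fQ)$.
If $\ord_\fq(\nu/\beta)=2l-1>0$, then $\dot S_\fq(\nu)=2l\,\psi_2(\fQ)\Lambda(\fQ)$.
\end{enumerate}
\end{lmm}

\begin{proof}
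(i) Let $v\ne p$. Twisting the local homomorphism by a central quadratic character $\eta$ multiplies both sums by $\eta(\nu/\beta)$.
So we may assume that it is unramified.
The set $\mathcal I_{j,v}(b)$ is in bijection with the local integral ideals of norm $(b)$.
Hence each sum is the coefficient of degree $\ord_v(\nu/\beta)$ in the Euler factor at $v$ of the common induced representation.

Let $v=p$. Since $A/D$ is a square in $\Q_p$, there is an isomorphism $K_A\otimes\Q_p\cong K_D\otimes\Q_p$.
Its $F$-linear extension identifies $\mathcal I_{1,p}$ with $\mathcal I_{2,p}$.
Since $C$ is a square in $\Q_p$, the decomposition groups above $p$ lie in $\Gal(\widetilde M/F(\sqrt C))=\pair{\rho^2,c}$.
This group meets both $\Gal(\widetilde M/M_j)$ in the center, where $\psi_1=\psi_2$. So the identification respects the characters.

(ii), (iii) Let $v_0$ be the prime given by Lemma \ref{parity}. Then $\nu/\beta$ is not a norm from $M_1$ at $v_0$.
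By (i), the factor $S_v(\nu)$ which involves $v_0$ vanishes. This proves (iii).
If $\mathcal I_{2,p}\cong\mathcal I_{1,p}$ is not empty, then $v_0\nmid p$. This proves (ii).

(iv) The Frobenius elements of $\fQ,\bar\fQ$ are $\rho c,\rho^3c$ in some order.
So both $\psi_2$ and $\Lambda$ change sign under $\fQ\mapsto\bar\fQ$. Summing over the ideals $\fQ^{2l-1-a}\bar\fQ^a$, we obtain
\begin{align*}
\dot S_\fq(\nu)=\psi_2(\fQ)\Lambda(\fQ)\sum_{a=0}^{2l-1}(-1)^a(2l-1-2a)=2l\,\psi_2(\fQ)\Lambda(\fQ).
\end{align*}
\end{proof}

\subsection{The case of Gross points}

For a prime $\ell\ne p$, we put
\begin{align*}
J_\ell(k,m):=-\psi_2(\tau_2)\sum_\nu\sum_{\fq\mid\ell}\dot S_\fq(\nu)S^\fq(\nu).
\end{align*}
Here and below, $\nu$ runs over the totally positive elements of $\mathfrak n\fd^{-1}$ of trace $mp^k$.
By (\ref{weight}), the number $J_\ell(k,m)$ does not depend on the choice of $\widetilde M$ and $\rho$.

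\begin{prp} \label{gross}
For $k\ge1$ and admissible $m$, we have
\begin{align*}
\pair{\dot Z_{D,k},T_mZ_{AC}}=\sum_{\ell\ne p}J_\ell(k,m)+O(p^k).
\end{align*}
\end{prp}

\begin{proof}
By (\ref{brandt}), (\ref{prim}) and Lemma \ref{class}, the left-hand side is, up to $O(p^k)$,
\begin{align*}
\frac1{2u_D}\sum_\nu\sum_{(e,\gamma)}\chi(\Nm t_e')\,\lambda(t_{e,\gamma}).
\end{align*}
Here $(e,\gamma)$ is as in Lemma \ref{count}, and $t_{e,\gamma}x_{D,k}$ is the element of $\mathcal N_k(t_ex_D)$ through which $\gamma$ factors.
Write $\gamma=(e/\bar e)h\gamma_2$.
The local morphism $h_p\gamma_2$ is primitive of degree $mp^k$, so it determines an element $u(h_p)x_{D,k}$ of $\mathcal N_k(x_D)$,
with $u(h_p)\in\wh\OO_D^\times/\wh\OO_{D,k}^\times$.
By (\ref{twist}) we have $t_{e,\gamma}=t_eu(h_p)$.
Moreover $\lambda(t_e)=\Lambda(e/\bar e)=\Lambda(\tau_2)-\Lambda(h)$. Hence
\begin{align*}
\lambda(t_{e,\gamma})=\kappa(h_p)-\sum_{\fq\nmid p}\Lambda(h_\fq),\qquad
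\kappa(h_p):=\Lambda(\tau_2)-\Lambda(h_p)+\lambda(u(h_p)).
\end{align*}
If we multiply $h_p$ by $e_0/\bar e_0$ with $e_0$ a unit, then $u(h_p)$ is multiplied by $t_{e_0}$.
So $\kappa$ is well-defined on $\mathcal I_{2,p}(\nu/\beta)$ up to $O(p^k)$.
By Lemma \ref{count} and (\ref{weight}), the term of $\nu$ equals
\begin{align*}
\psi_2(\tau_2)\Bigl(\sum_{h_p}\psi_2(h_p)\kappa(h_p)\prod_{v\ne p}S_v(\nu)-\sum_{\fq\nmid p}\dot S_\fq(\nu)S^\fq(\nu)\Bigr).
\end{align*}
The first part vanishes by Lemma \ref{local}-(ii).
\end{proof}

\subsection{The case of Heegner points}

In this subsection, let $\ell\ne p$ be a prime which splits in neither $K_A$ nor $K_{CD}$.
Equivalently, the primes of $F$ above $\ell$ are inert in $M_1$. They have degree one, and $\ell\nmid N$.
We assume that they split in $M_2$ and are unramified in $\widetilde M$.
Since $\psi_1$ is trivial on $\wh F^\times$, it is then trivial on $(M_1\otimes\Q_\ell)^\times$.

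Let $\mathfrak L\mid\ell$ be a place of $\overline\Q$, and let $w,\fQ,\fq$ be the primes of $M,M_2,F$ below it.
Let $x,y$ be the reductions of $x_A,x_{CD}$ at $\mathfrak L$. They are supersingular.
Comparing Tate modules, we identify $\wh\HH$ with $\wh\HH_B$ away from $\ell$, compatibly with $Q$.
Let $W$ be the completed strict henselization of $\OO_{M_1}$ at $\mathfrak L$, with uniformizer $\varpi$. It is also that of $\OO_M$.
Our Heegner points have smooth models over $W$.
The following is due to Howard-Yang, and rests on Gross's theory of canonical liftings \cite{Gr}.
By our normalization of the CM actions, their reflex prime is $\fq$.

\begin{prp}[{\cite[\S 2]{HY}}] \label{hy}
The values of $Q$ on $\HH\otimes\Z_\ell$ generate $\fq\fd^{-1}\otimes\Z_\ell$.
A non-zero $\gamma\in\HH$ with $Q(\gamma)=\nu$ lifts to $W/\varpi^a$ if and only if $a\le\frac12(\ord_\fq(\nu\fd)+1)$.
The same holds for each pair $t_ex,t_e'y$.
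\end{prp}

Thus $\wh\HH$ has a generator $\gamma_0$ which equals $\gamma_1$ away from $\ell$ and satisfies $Q(\gamma_0)=\beta\varpi_\fq$.
We choose $\tau\in\wh M_1^\times$ such that $\tau\gamma_0\in\HH\otimes\Q$.
The next lemma determines $\psi_1(\tau)$ as $\mathfrak L$ varies.

\begin{lmm} \label{recip}
Put $\omega:=i\,\psi_1(\tau_1)$. Then $\omega=\pm1$ and $\psi_1(\tau)=\omega\,\psi_2(\fQ)$.
\end{lmm}

\begin{proof}
The character $\chi\circ\Nm_{F/\Q}$ is unramified at all places, including the real ones, and $\tau_1\bar\tau_1\in F^\times\beta^{-1}$.
As $\fd$ is principal, (\ref{genus}) gives
$\psi_1(\tau_1)^2=\psi_1(\tau_1/\bar\tau_1)=\leg CN=-1$. Hence $\omega=\pm1$.

Let $\Fr\in\Gal(\overline\Q/F)$ fix $\mathfrak L$ and induce the $\ell$-th power map on the residue field.
It is non-trivial on $M_1$, so $\sigma:=\Fr\circ c$ fixes $M_1$. Let $e\in\wh M_1^\times$ correspond to $\sigma$.
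For $d=A,CD$, we take a model $E_d$ of $\mathbb C/\OO_d$ over $\overline\Q\cap\mathbb R$.
Then $E_d^\Fr=E_d^\sigma$, and $c$ acts on the adelic Tate module $H_1(E_d,\Q)\otimes\wh\Z$ through a $K_d$-antilinear automorphism $c_d$ of $H_1(E_d,\Q)$.
By the main theorem of complex multiplication, there are quasi-isogenies $\iota_d\colon E_d^\sigma\to E_d$
such that $\iota_A\circ\sigma=t_e$ and $\iota_{CD}\circ\sigma=t_e'$ on the Tate modules. Therefore
\begin{align*}
\Pi_A:=\iota_A\circ\Fr=t_e\circ c_A,\qquad\Pi_{CD}:=\iota_{CD}\circ\Fr=t_e'\circ c_{CD}.
\end{align*}
Away from $\ell$, the map $\Fr$ on Tate modules is induced by the relative Frobenius isogeny of the reduction of $E_d$.
So $\Pi_d$ is induced by a self-quasi-isogeny of this reduction.

We now work away from $\ell$. Put $\gamma:=\tau\gamma_0$, $\gamma_B:=\tau_1\gamma_1$ and $a:=\tau/\tau_1$, so that $\gamma=a\gamma_B$.
By (\ref{twist}) we have
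\begin{align*}
\Pi_{CD}\circ\gamma\circ\Pi_A^{-1}=(e/\bar e)\,\bar a\,(c_{CD}\circ\gamma_B\circ c_A^{-1}).
\end{align*}
The left-hand side lies in $\HH\otimes\Q=M_1\gamma$, and the last factor lies in $\HH_B\otimes\Q=M_1\gamma_B$.
Hence $a/\bar a=z\,e/\bar e$ with $z\in M_1^\times$. Necessarily $z\bar z=1$.
By Hilbert 90 we obtain $a\in eM_1^\times\wh F^\times$ away from $\ell$.
Since $\psi_1$ is trivial on $M_1^\times$, on $\wh F^\times$, and at $\ell$, we have
\begin{align*}
\psi_1(a)=\psi_1(e)=\psi_1(\Fr\circ c)=i\,\psi_2(\Fr)=i\,\psi_2(\fQ)
\end{align*}
by (\ref{dihedral}).
\end{proof}

\begin{prp} \label{heeg}
For $k\ge1$ and admissible $m$, we have
\begin{align*}
(Z_{A,k}\cdot T_mZ_{CD})_w=\omega\,\psi_2(\fQ)\sum_\nu\frac{\ord_\fq(\nu/\beta)+1}2\,S^\fq(\nu).
\end{align*}
\end{prp}

\begin{proof}
Since $m$ is admissible, $\ell\nmid mpN$.
So all isogenies of degree dividing $mp^k$ are \'etale, and both divisors are combinations of sections over $W$.
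Two such sections $x',y'$ have intersection number $\frac12\sum_{a\ge1}\#\mathrm{Isom}_{W/\varpi^a}(x',y')$
(\cite[Chap.\ III, Proposition 6.1]{GZ}, see also \cite[\S 4]{Co}).
The bijection (\ref{prim}) holds over each $W/\varpi^a$.
By Lemma \ref{class} and Proposition \ref{hy}, the left-hand side is therefore
\begin{align*}
\frac12\sum_\nu\frac{\ord_\fq(\nu/\beta)+1}2\sum_{(e,\gamma)}\chi(\Nm t_e').
\end{align*}
By Lemma \ref{count} and (\ref{weight}), the inner sum is $2\psi_1(\tau)^{-1}\sum\psi_1(h)$, where $h$ runs over $\mathcal I_1(\nu/\beta\varpi_\fq)$.
The factor of this sum at $\fq$ is $1$ or $0$ according as $\ord_\fq(\nu/\beta)$ is odd or even.
The product of the other factors is $S^\fq(\nu)$ by Lemma \ref{local}-(i), and it vanishes in the even case by Lemma \ref{local}-(iii).
We conclude by Lemma \ref{recip}.
\end{proof}

\section{A formula of Gross-Kohnen-Zagier type}

\begin{thm} \label{main1}
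We have
\begin{align*}
\frac{\pair{\ff,Z_{AC}}}{\pair{\ff,\ff}}\int\lambda\,d\theta=\pm\,\mathcal E_p\,\frac{\pair{P_A,P_{CD}}_\lambda}{\deg\varphi}.
\end{align*}
\end{thm}

\begin{proof}
Let $\ell\ne p$, and assume that $\widetilde M/F$ is unramified above $\ell$. We claim that
\begin{align} \label{IJ}
I_\ell(k,m)=-\omega\,\psi_2(\tau_2)\,J_\ell(k,m)
\end{align}
for all $k\ge1$ and all admissible $m$. There are three cases.

If the primes of $F$ above $\ell$ split in $M_1$, then $\ell$ splits in $K_A$ or $K_{CD}$.
Both sides vanish, by (\ref{disj}) and Lemma \ref{local}-(iii).

If they are inert in $M_2$, then $\Lambda$ vanishes on $(M_2\otimes\Q_\ell)^\times$, because it vanishes on the units and on $(F\otimes\Q_\ell)^\times$.
Since $\lambda_M=2\Lambda\circ\Nm_{M/M_2}$, both sides vanish again.

Otherwise each $\fq\mid\ell$ is inert in $M_1$ and splits as $\fQ\bar\fQ$ in $M_2$.
There are two places of $M$ above $\fq$. The one above $\fQ$ satisfies $\lambda_M(\varpi_w)=4\Lambda(\fQ)$.
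By Proposition \ref{heeg} and Lemma \ref{local}-(iii), (iv), the two places together contribute
\begin{align*}
\omega\,\psi_2(\fQ)\Lambda(\fQ)\sum_\nu(\ord_\fq(\nu/\beta)+1)\,S^\fq(\nu)=\omega\sum_\nu\dot S_\fq(\nu)S^\fq(\nu)
\end{align*}
to $I_\ell(k,m)$. This proves (\ref{IJ}).

The numbers $I_\ell$ and $J_\ell$ do not depend on $\widetilde M$.
By (\ref{unram}), one choice of $\widetilde M$ serves for any two given primes $\ell$.
Hence there is a single sign $\delta$ such that $J_\ell(k,m)=\delta I_\ell(k,m)$ for all $\ell,k,m$.
Now Lemma \ref{proj} and Propositions \ref{gross}, \ref{height} give
\begin{align*}
n\,\frac{\pair{\ff,\dot Z_{D,k}}\pair{\ff,Z_{AC}}}{\pair{\ff,\ff}}=\pair{\dot Z_{D,k},TZ_{AC}}
=\delta\,\frac n{\deg\varphi}\pair{\varphi(Z_{A,k}),P_{CD}}_\lambda+O(p^k).
\end{align*}
We combine the equations for $k$ and $k-1$ as in Lemma \ref{stab}, and let $k\to\infty$.
\end{proof}

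\section{The leading term formulas}

\subsection{The anticyclotomic case}

When $L'(E,1)L'(E^D,1)\ne0$, the theorems of Gross-Zagier \cite{GZ} and Kolyvagin \cite{Ko} show that $E(\Q)$ and $E^D(\Q)$ have rank one.
We then take points $P^\pm\in E(K)$ of infinite order with $cP^\pm=\pm P^\pm$.

\begin{thm} \label{main2}
Let $D$ be prime to $N$, and let $p\nmid ND$ be any prime at which $E$ is ordinary. Assume {\rm(\ref{sign})}.
\begin{enumerate}
\item If $L'(E,1)L'(E^D,1)\ne0$, then
\begin{align*}
\mathcal L_p^-(\exp(s\lambda))=-\mathcal E_p^2\,\frac{\sqrt{|D|}L'(E,1)L'(E^D,1)}{\Omega\,\hat h(P^+)\hat h(P^-)}\,\pair{P^+,P^-}_\lambda^2\,s^2+O(s^4).
\end{align*}
The fraction is a rational number.
\item If $L'(E,1)L'(E^D,1)=0$, then $\mathcal L_p^-(\exp(s\lambda))=O(s^4)$.
\end{enumerate}
\end{thm}

\begin{proof}
The function $\mathcal L_p^-(\exp(s\lambda))$ is even in $s$, and $\int d\theta=0$. Hence
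\begin{align*}
\mathcal L_p^-(\exp(s\lambda))=-\frac{(\int\lambda\,d\theta)^2}{\pair{\ff,\ff}}s^2+O(s^4).
\end{align*}
Proposition \ref{cst} gives
\begin{gather*}
L'(E,1)L(E^A,1)=\frac{\Omega\,\hat h(P_A)}{\sqrt{|A|}\deg\varphi},\qquad
L'(E^D,1)L(E^C,1)=\frac{\Omega\,\hat h(P_{CD})}{\sqrt{|CD|}\deg\varphi},\\
L(E^A,1)L(E^C,1)=\frac{\Omega\,\pair{\ff,Z_{AC}}^2}{\sqrt{|AC|}\,\pair{\ff,\ff}}.
\end{gather*}
By Lemma \ref{AC}-(iv) we have $\pair{\ff,Z_{AC}}\ne0$. Put
\begin{align*}
\varrho:=\frac{\pair{\ff,\ff}}{(\deg\varphi)^2\pair{\ff,Z_{AC}}^2}\in\Q^\times.
\end{align*}
These three formulas and the square of Theorem \ref{main1} yield
\begin{align} \label{two}
\frac{\sqrt{|D|}L'(E,1)L'(E^D,1)}\Omega=\varrho\,\hat h(P_A)\hat h(P_{CD}),\qquad
\frac{(\int\lambda\,d\theta)^2}{\pair{\ff,\ff}}=\varrho\,\mathcal E_p^2\pair{P_A,P_{CD}}_\lambda^2.
\end{align}
In case (ii), one of $P_A,P_{CD}$ is torsion, so $\int\lambda\,d\theta=0$.

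In case (i), neither point is torsion.
After tensoring with $\Q$, the Galois action on Heegner points shows that $P_A$ lies in $E(\Q)\oplus E^A(\Q)$, and $P_{CD}$ lies in $E^C(\Q)\oplus E^D(\Q)$.
The groups $E^A(\Q)$ and $E^C(\Q)$ are finite by Lemma \ref{AC}-(iv) and \cite{Ko}.
Hence $P_A$ and $P_{CD}$ are non-zero rational multiples of $P^+$ and $P^-$. The assertion follows from (\ref{two}).
\end{proof}

\subsection{The case of two variables}

\begin{crl} \label{twovar}
Let $D$ be prime to $N$, and let $p\nmid ND$ be an odd prime at which $E$ is ordinary.
Assume that $L(E,s)$ and $L(E^D,s)$ have simple zeros at $s=1$.
Then Conjecture \ref{pBSD} holds for every $\mu$.
\end{crl}

\begin{proof}
We have $r=2$ and $\Reg_\infty=\hat h(P^+)\hat h(P^-)$.
Write $\mu=\mu^++\lambda$ with $\mu^+$ cyclotomic and $\lambda$ anticyclotomic.
By the equivariance of the pairings under $c$,
\begin{align*}
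\Reg_\mu=\pair{P^+,P^+}_{\mu^+}\pair{P^-,P^-}_{\mu^+}-\pair{P^+,P^-}_\lambda^2=\Reg_{\mu^+}+\Reg_\lambda.
\end{align*}
We use three consequences of the interpolation formula for $\mathcal L_p$ (\cite{PR2}, \cite[\S 1.1]{Di}).

First, at an anticyclotomic character $\xi$ of conductor $p^k>1$, the value of $\mathcal L_p$ is
$\alpha^{-2k}p^k\sqrt{|D|}L(E/K,\xi,1)/\Omega$. This equals $\mathcal L_p^-(\xi)$ by Proposition \ref{cst}-(i).
So the two functions agree on the anticyclotomic line, and Theorem \ref{main2}-(i) gives the conjecture for $\lambda$.

Second, on the cyclotomic line, $\mathcal L_p$ is the product of the $p$-adic $L$-functions of $E$ and $E^D$,
up to the ratio of periods and a factor which is $1$ at the trivial character.
The unit root for $E^D$ is $\leg Dp\alpha$.
The conjecture for $\mu^+$ is thus the product of the leading term formulas for these two curves of analytic rank one, which are known (\cite{PR1}, \cite[Theorem A]{Di}).

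Third, $\mathcal L_p$ is invariant under the action of $c$ on $\Gamma$.
Its constant and linear terms at the trivial character vanish, since they vanish on both lines.
Its quadratic term is a quadratic form in $\mu$ which is invariant under $\lambda\mapsto-\lambda$.
So the value of this form at $\mu$ is the sum of its values at $\mu^+$ and at $\lambda$, and the same is true of $\Reg_\mu$.
\end{proof}

\begin{rmk}
We have not shown that $\pair{P^+,P^-}_\lambda\ne0$.
Under {\rm(\ref{sign})}, Theorem \ref{main2} says that $\mathcal L_p^-(\exp(s\lambda))$ has a zero of order exactly two
if and only if $\ord_{s=1}L(E/K,s)=2$ and this height is non-zero.
The other case with $r=2$, where one of $E,E^D$ has analytic rank two, is not covered by our argument.
There the cyclotomic part of Conjecture \ref{pBSD} is the $p$-adic Birch and Swinnerton-Dyer conjecture for a curve of rank two over $\Q$.
\end{rmk}

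\end{document}
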